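# Peierls order at phonon frequencies far above the gap in the one-dimensional Holstein model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The half-filled Holstein chain of spinless fermions and quantum phonons of frequency $\omega$ is studied rigorously at weak coupling $\lambda$. Lattice fluctuations are usually expected to destroy the charge-density wave once $\omega$ is comparable to the mean-field gap $\Delta\simeq8te^{-1/\lambda}$. We prove that long-range order persists up to $\omega=c\Delta/[\sqrt\lambda\ln(1/\lambda)]$, and that the order parameter approaches its mean-field value when $\omega$ is small on this scale. The ratio of the critical frequency to the gap therefore diverges as $\lambda\to0$. The same holds for fermions with spin.

## I. Introduction

In many quasi-one-dimensional materials the phonon frequency is not small compared with the Peierls gap, and zero-point motion competes with the lattice distortion. The simplest model of this competition is the Holstein chain,
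$$H=-t\sum_n(c_n^\dagger c_{n+1}+{\rm h.c.})-g\sum_n\rho_n(a_n+a_n^\dagger)+\omega\sum_na_n^\dagger a_n,\qquad\rho_n=c_n^\dagger c_n-\tfrac12 .$$
We take $N/2$ fermions on a ring of $N$ sites. The boundary condition is antiperiodic for even fermion number and periodic for odd, so the equivalent spin chain is periodic. The dimensionless coupling and the ground-state order parameter are
$$\lambda=\frac{g^2}{\pi t\omega},\qquad m_e^2=\Big\langle\Big(\frac1N\sum_n(-1)^n\rho_n\Big)^2\Big\rangle .$$
Mean-field theory gives a gap $\Delta\simeq8te^{-1/\lambda}$ and $m_{\rm MF}=\Delta/2\pi\lambda t$.

Hirsch and Fradkin [1] found a transition from a metal to a charge-density wave at nonzero coupling. McKenzie, Hamer, and Murray [2] located it by Green's function Monte Carlo, compared $m_e$ with $m_{\rm MF}$, and left the region $t\gg\omega$ for further study. Density matrix renormalization group (DMRG) calculations [3] then supported a Kosterlitz-Thouless transition lying near the curve $\omega=\Delta$ for large $t/\omega$.

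That curve is the prediction of the two-cutoff renormalization group of Caron and Bourbonnais [4]. Retardation has also been treated by a saddle-point expansion [5] and by a frequency-dependent renormalization group [6]. For fermions with spin, Zhao *et al.* [7] argued that the critical value of $\omega/\Delta$ tends to a constant near one at weak coupling.

Less is known rigorously. There is no order at sufficiently small coupling for fixed $t/\omega$ [8], whereas the static model is ordered at every coupling [9,10]. With quantum phonons, order has been proved after adding a phonon dispersion or an intersite repulsion [11]. Fabbri and Goller [12] used chessboard estimates to prove order in the related Gross-Neveu models with many flavours.

This paper shows that the criterion $\omega\sim\Delta$ fails at weak coupling. Put $\Omega=\sqrt\lambda\,\omega$.

**Theorem.** *For every $\epsilon>0$ there is $c_0>0$ such that, if*
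$$\lambda\le c_0\qquad\text{and}\qquad\Omega\ln(1/\lambda)\le c_0\Delta,\tag{1}$$
*then $|m_e/m_{\rm MF}-1|\le\epsilon$ for all sufficiently large $N$ divisible by a certain integer depending on $\epsilon$ and $\lambda$.*

In this regime the variance $g^2$ of the potential on a single site can exceed $\Delta^2$ by a factor exponentially large in $1/\lambda$. The shift in the phonon zero-point energy similarly exceeds the condensation energy. We avoid computing this shift by comparing with a convex action that contains the same one.

Section II sets up the functional integral. Section III treats fermions in a given rough field. Section IV introduces the convex action. The theorem is proved and discussed in Section V.

## II. Functional integral and known results

Below, $C$ and $c$ denote positive absolute constants. Given $\epsilon<1/4$, we choose in this order a small $\gamma$, a large integer $J$, a small $\delta\ll\gamma^2$, a small $h$, a large $\Theta$, and finally $c_0$.

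We write $x=(n,\tau)$, $\int=\sum_n\int_0^\beta d\tau$, $\|f\|^2=\int|f|^2$, and $V=N\beta$. The symbol $o(V)$ refers to $N,\beta\to\infty$ with all other parameters fixed.

### A. Mean-field theory

Let $U=2g^2/\omega=2\pi\lambda t$ and
$$e(q,\nu)=(\nu^2+4t^2\sin^2q)^{1/2},\qquad I(s)=\int\frac{dq\,d\nu}{(2\pi)^2}\frac1{e^2+s}.$$
The gap is defined by $I(\Delta^2)=1/U$, and $m_{\rm MF}=\Delta/U$. For $s\le t^2$,
$$c/ts\le-I'(s)\le C/ts.\tag{2}$$

### B. The fermion determinant

The staggered field $\phi_n=-(-1)^ng(a_n+a_n^\dagger)$ has weight $e^{-\mathcal S(\phi)}w(\phi)$, where
$$\mathcal S=\frac{\|\phi\|^2}{2U}+\frac{\|\dot\phi\|^2}{4\pi t\Omega^2}$$
and $w$ is the fermion trace over all particle numbers. Let $\Xi=\int d\phi\,e^{-\mathcal S}w$.

The world-line expansion writes $w$ as a positive sum of exponentials linear in $\phi$. Hence $\ln w$ is convex. Projecting on even and odd particle number gives $w=\frac12\sum_\theta\pm w_\theta$, where $\theta$ runs over the four periodic or antiperiodic conditions in space and time. Each free-fermion trace $w_\theta$ is a signed sum over the same world lines, so
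$$|w_\theta|\le w\le2\max_{\theta'}|w_{\theta'}|.\tag{3}$$

We keep finitely many Matsubara modes of $\phi$, and all bounds will be uniform in their number. The cutoff is removed by dominated convergence, since $w$ is continuous in $L^2$ and $w(\phi)\le w(0)e^{\int|\phi|/2}$.

Let $\sigma=(-1)^n$ and let $S$ be the lattice shift. After multiplication by $\sigma$ and a gauge transformation by signs, the fermion operator is
$$M=D+\phi,\qquad D=\sigma\partial_\tau+t(S-S^{-1}),\qquad D^\dagger=-D,\qquad D^\dagger D=e^2 .$$
For a bounded function $m\ge0$ define the Fredholm determinant
$$\Phi_\theta(\phi,m)=\tfrac12\ln\det\big[(M^\dagger M+m)(e^2+\Delta^2)^{-1}\big].$$
The usual determinant formula reads $|w_\theta(\phi)|=|w_\theta(\Delta)|e^{\Phi_\theta(\phi,0)}$. We often omit $\theta$. For constant $s$, $\Phi(-\phi,s)=\Phi(\phi,s)$, because $M^\dagger M$ and $MM^\dagger$ have the same spectrum.

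Since $M^\dagger M+m=e^2+[\phi,D]+\phi^2+m$, the function $\Phi$ is jointly concave in the variables $\phi$ and $u=\phi^2+m$. In particular,
$$\Phi(\phi+Z,m)\le\Phi(\phi,s)+\ell(Z)+\tfrac12\int(Z^2+m-s)\,G(x,x),\tag{4}$$
where $G=(M^\dagger M+s)^{-1}$ and $\ell$ is the derivative of $\Phi(\cdot,s)$ at $\phi$. The use of concavity in the squared operator goes back to Kennedy and Lieb [9].

For $s=\eta^2$ define
$$\mathcal D=\begin{pmatrix}0&M^\dagger\\M&0\end{pmatrix},\qquad R=(\mathcal D-i\eta)^{-1},\qquad\mathcal G=RR^\dagger=R^\dagger R .$$
A field $X$ enters $\mathcal D$ as $\hat X=\tau_1X$, with $\tau_1$ the Pauli matrix. We have ${\rm Tr}\,G=\frac12\|R\|_{\rm HS}^2$ and $\ell(Z)=\frac12{\rm Re}\int Z\,{\rm tr}\,\tau_1R(x,x)$, where $R(x,x)$ is the mean of the two equal-time limits.

### C. Reflection positivity

Flip the spins on one sublattice. The hopping becomes $-t\sum(S_n^+S_{n+1}^++S_n^-S_{n+1}^-)$, and the coupling becomes $\sum\phi_nS_n^z$. Cut the ring through two opposite bonds and expand in the hopping across the cuts. Every term is a real functional of one half times its mirror image.

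Reflection reverses the charge, so the projection on half filling is also a sum of such products. Thus the half-filled path measure, denoted ${\rm Prob}$, is reflection positive in space. It is also reflection positive in time. By the Schwarz inequality no charge sector outweighs the half-filled one, so
$${\rm Prob}(\mathcal E)\le(N+1)\,\Xi^{-1}\int_{\mathcal E}d\phi\,e^{-\mathcal S}w.\tag{5}$$

Tile the torus by blocks of area $|B|$, with an even number in each direction. For events $\mathcal E_i$ in distinct blocks, the chessboard estimate [13] states that
$${\rm Prob}\big(\textstyle\bigcap_i\mathcal E_i\big)\le\prod_i{\rm Prob}(\mathcal E_i^\#)^{|B|/V}.\tag{6}$$
Here $\mathcal E^\#$ is the event that the reflected copy of $\mathcal E$ occurs in every block.

### D. Log-concave measures

Let $\mu\propto\exp[-\frac12\langle Y,\mathcal C^{-1}Y\rangle-\text{convex function}]$ in finite dimension, and let $\|\cdot\|_p$ be the $L^p(\mu)$ norm. We use two standard results.

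First [14], for $p\ge2$,
$$\|F-\mathbb EF\|_p\le C\sqrt p\,\big\|\langle\nabla F,\mathcal C\nabla F\rangle^{1/2}\big\|_p.\tag{7}$$
Second [15], a field with law $\mu'$ can be realized as $Y+X$, where $Y$ has law $\mu$ and
$$\tfrac12\mathbb E\langle X,\mathcal C^{-1}X\rangle\le{\rm Ent}(\mu'|\mu).\tag{8}$$

## III. Fermions in a rough field

### A. Scales

Let $\psi$ be a smooth decreasing function, equal to 1 on $[0,1]$ and to 0 beyond 2. For $j\ge0$ put
$$E_j=2^j\Delta,\quad P_j=\psi(e/E_j),\quad\bar P_j=P_{j+1},\quad Q_j=P_j-P_{j-1},\quad\delta_j=2^{-2j/5}\delta,$$
with $P_{-1}=0$. We call $e$ the energy of a Fourier mode. It is subadditive, so the energies in a product are at most the sums of those in its factors.

For smooth compactly supported $F$, the kernel $K$ of $F(\nu/E_j,2t\sin q/E_j)$ on $\mathbb Z\times\mathbb R$ obeys
$$\int|K|(1+E_j|x|)(1+\Delta|x|)^3\le C,\quad\sup|K|\le\frac{CE_j^2}t,\quad\sup_n\int|K|\,d\tau\le\frac{CE_j}t,\tag{9}$$
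where $|x|=|\tau|+|n|/t$. This follows by integration by parts. For $E_j>t$ one uses that every $q$ derivative is $O(t/E_j)$. Kernels on the torus are obtained by periodization.

For an operator, $|\cdot|$ denotes the larger of its norms on $L^1$ and $L^\infty$. Throughout this section
$$\Delta^2/2\le a^2+\eta^2\le3\Delta^2,$$
and $R_0,\mathcal G_0$ refer to the constant field $a$. With $r_j=R_0Q_j$, Eq. (9) gives $|r_j|\le C/E_j$.

### B. Regular fields

Call a smooth field $Y$ *regular* if, for all $\theta,a,\eta$ and $i>j\ge0$,
$$|\bar P_j\hat Y\bar P_j|\le C_0\delta_jE_j,\qquad|\bar P_j\hat Yr_i\hat Y\bar P_j|\le C_0\delta_i\delta_jE_j.\tag{10}$$
The absolute constant $C_0$ is fixed in Lemma 3. Treating the second-order term as separate data is an idea from rough path theory and singular stochastic equations [16].

**Lemma 1.** *For regular $Y$, the resolvent $R$ of the field $Y+a$ exists, and*
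$$\|R-R_0\|_{2\to\infty}\le C\delta/\sqrt t,\tag{11}$$
$$\|\mathcal G-\mathcal G_0\|_{1\to\infty}+\|R\tau_1R-R_0\tau_1R_0\|_{1\to\infty}+\Delta\|\mathcal GR-\mathcal G_0R_0\|_{1\to\infty}\le C\delta/t,\tag{12}$$
$$\|\mathcal G\|_{2\to\infty}+2^{2k/5}\|(1-P_k)\mathcal G\|_{2\to\infty}\le C/(\Delta\sqrt t)\qquad(k\ge0).\tag{13}$$

*Proof.* Let $r_{>j}=\sum_{i>j}r_i$ and
$$A_j=(1+r_{>j}\hat Y)^{-1},\qquad A_j'=(1+\hat Yr_{>j})^{-1},\qquad W_j=\hat YA_j .$$
These exist for large $j$. Write $\bar W_j=\bar P_jW_j\bar P_j$ and $\bar Y_j=\bar P_j\hat Y\bar P_j$. Whenever $\tilde r_j=\sum_{n\ge0}(-r_j\bar W_j)^nr_j$ converges, they exist at $j-1$ as well, with
$$A_{j-1}=A_j-A_j\tilde r_jW_j,\qquad W_{j-1}=W_j-W_j\tilde r_jW_j .$$
Summing these recursions gives
$$\bar W_j=\bar Y_j-\sum_{i>j}\bar P_j\bar W_i\tilde r_i\bar W_i\bar P_j,\qquad A_j\bar P_j=\bar P_j-\sum_{i>j}(A_i\bar P_i)\tilde r_i\bar W_i\bar P_j.\tag{14}$$

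We claim $|\bar W_j-\bar Y_j|\le4C_0\delta_j^2E_j$. This holds for large $j$, since the right side grows with $j$. If it holds for all $i>j$, then
$$|\tilde r_i-r_i|\le C\delta_i/E_i,\qquad|\bar W_i\tilde r_i\bar W_i-\bar Y_ir_i\bar Y_i|\le C\delta_i^3E_i .$$
Now $\sum_{i>j}\delta_i^3E_i\le C\delta_j^3E_j$ and $\sum_{i>j}\delta_i<3.2\,\delta_j$. For small $\delta$, Eqs. (10) and (14) prove the claim at $j$.

The same downward induction in the second equation of (14) gives $|A_j\bar P_j-\bar P_j|\le C\delta_j$, and likewise for $\bar P_jA_j'$. Multiply that equation by $1-P_k$ and maximize over $j\le k-2$. The maximum $z$ of $|(1-P_k)A_j\bar P_j|$ satisfies $z\le C\delta z+C\delta_k$, so $z\le C\delta_k$.

The recursions also give $A_{j-1}r_{>j-1}-A_jr_{>j}=A_j\tilde r_jA_j'=:R_j$. Hence $R=\sum_{j\ge0}R_j$. By (9), for $1\le b\le b'\le\infty$,
$$\|R_j\|_{b\to b'}+\delta_j^{-1}\|R_j-r_j\|_{b\to b'}\le CE_j^{-1}(E_j^2/t)^{1/b-1/b'}.$$
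Summation gives (11).

In a product of resolvents, use this bound with $b<b'$ on the factor of lowest scale and with $b=b'$ on the others. For example, the first two terms of (12) are at most
$$C\sum_{i\ge j}\frac{\delta_jE_j}{tE_i}\le\frac{C\delta}t.$$
The third term and $\|\mathcal G\|_{2\to\infty}$ are handled in the same way. In $(1-P_k)R_iR_j^\dagger$, the terms with $i\le k-2$ gain the factor $z$. The others sum to at most $C(k+1)2^{-k}/(\Delta\sqrt t)$. ∎

In particular,
$$|G(x,x)-I(a^2+\eta^2)|\le C\delta/t+o(1),\qquad\|R\|_{2\to\infty}^2+\|R\|_{1\to2}^2\le C/U.\tag{15}$$

### C. Adding a square-integrable field

**Lemma 2.** *Let $Y$ be regular, $X$ smooth, and $\eta>0$. Put $\mathcal N^2=\Delta^2V+\|X\|^2+\|\dot X\|^2/\Delta^2$. For the field $Y+a+X$,*
$${\rm Tr}\,G\ge VI(a^2+\eta^2)-\frac C{t\eta\Delta}\Big[(\delta+J2^{-J/5})\mathcal N^2+J\mathcal N\|P_{J+3}X\|\Big]-o(V).$$

*Proof.* Let $R,\mathcal G$ belong to $Y+a$, and $R_X$ to $Y+a+X$. Insert $R_X-R=-R\hat XR+R_X\hat XR\hat XR$ into
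$$\|R_X\|_{\rm HS}^2\ge\|R\|_{\rm HS}^2+2{\rm Re\,Tr}(R_X-R)R^\dagger .$$
Since $R_X$ has norm at most $1/\eta$,
$${\rm Tr}\,G\ge\tfrac12{\rm Tr}\,\mathcal G-|{\rm Tr}\,\hat X\mathcal GR|-\eta^{-1}\|\hat XR\hat X\mathcal G\|_{\rm tr}.$$
The first term is given by (15). The quantity ${\rm tr}\,\tau_1(\mathcal G_0R_0)(x,x)$ is a constant of size at most $C/t\Delta$. By (12), the second term is therefore at most $C\sqrt V(\delta\|X\|+\|P_{J+3}X\|)/t\Delta$.

For the trace norm we use $\|\hat XK\|_{\rm HS}\le C\|X\|\,\|K\|_{2\to\infty}$. By (11) and (13), replacing the middle $R$ by $R_0=\sum_jr_j$ costs $C\delta\|X\|^2/t\Delta$. Also $\|\hat Xr_j\|_{\rm HS}\le C\|X\|/\sqrt t$.

For $j\le J$ we have $r_j=r_jP_{J+1}$. Only $P_{J+3}X$ contributes to $P_{J+1}\hat XP_J$. Hence (13) gives
$$\|P_{J+1}\hat X\mathcal G\|_{\rm HS}\le C\big(2^{-2J/5}\|X\|+\|P_{J+3}X\|\big)/(\Delta\sqrt t).$$

For $j>J$ put $k=\lfloor j/2\rfloor$, and let $X_<$ be the part of $X$ with $|\nu|\le E_k$. Then
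$$\|\hat X\mathcal G-\hat X_<P_k\mathcal G\|_{\rm HS}\le C\big(2^{-2k/5}\|X\|+\|\dot X\|/E_k\big)/(\Delta\sqrt t).$$
In $\hat Xr_j\hat X_<P_k\mathcal G$ we may restrict $r_j$ to $|\nu|\le3E_k$. This improves the bound on $\|\hat Xr_j\|_{\rm HS}$ by a factor $C2^{(k-j)/2}$. Scale $j$ thus contributes at most $C2^{-j/5}\mathcal N^2/t\Delta$. Summing over $j$ proves the lemma. ∎

## IV. A convex reference action

### A. Definition

Put $1/U'=1/U-\gamma/t$ and
$$\Psi^0(\phi)=\sup_{m\ge0}\Big[\Phi_\theta(\phi,m)-\frac1{2U'}\int m\Big],\qquad\Psi(\phi)=\tfrac12[\Psi^0(\phi)+\Psi^0(-\phi)].$$
The supremum is finite, by (4) at zero field and large $s$. Moreover
$$\Psi^0(\phi)-\frac{\|\phi\|^2}{2U'}=\sup_{u\ge\phi^2}\Big[\Phi_\theta-\frac1{2U'}\int u\Big]$$
is concave in $\phi$, because it is a partial supremum of a jointly concave function over a convex set.

The measure $\mu\propto e^{-\mathcal S+\Psi}$ therefore satisfies (7) and (8) with
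$$\mathcal C^{-1}=\frac\gamma t+\frac{\nu^2}{2\pi t\Omega^2}.$$
This covariance is diagonal in $n$. With $\Omega'=\Omega/\sqrt\gamma$ and large $\beta$,
$$\langle f,\mathcal Cf\rangle\le2t\Omega'\sum_n\Big(\int|f|\,d\tau\Big)^2.\tag{16}$$

The measure $\mu$ is even and invariant under time translations. It is also invariant under translation by one site, since conjugation by $\sigma S$ maps $D+\phi$ to $-(D-S\phi)$. Its partition function is $\Xi_\theta=|w_\theta(\Delta)|\int d\phi\,e^{-\mathcal S+\Psi}$.

### B. Typical fields

**Lemma 3.** *Assume (1), and let $Y$ have law $\mu$. Then $Y=\tilde Y+Z$, where $\tilde Y$ is regular and an odd function of $Y$, and*
$$\mathbb E\big(\|Z\|^2+\|\dot Z\|^2/\Delta^2\big)\le\delta^2\lambda^2\Delta^2V.$$

*Proof. Moments.* Let $Y_k=Q_kY$. For $i\ge1$ write $DQ_i/e^2=\sigma b_i^0+b_i^1$, where
$$b_i^0=\partial_\tau Q_i/e^2,\qquad b_i^1=t(S-S^{-1})Q_i/e^2 .$$
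The kernel of $b_i^\alpha$ is real, odd, and supported on $n\equiv\alpha\pmod2$. By (7), (9), and (16),
$$\|Y_k(x)\|_p\le C(p\Omega'E_k)^{1/2}.$$

For $|k-i|\le4$, $|l-i|\le4$, and $j<i-10$, consider
$$F=P_{j+4}\big(Y_k\cdot b_i^\alpha Y_l\big).$$
Its mean vanishes, since the spectral density of $Y$ is even and $b_i^\alpha$ is odd. With $K$ the kernel of $P_{j+4}$ centred at $x$,
$$\nabla F(x)=Q_k(K\cdot b_i^\alpha Y_l)-Q_lb_i^\alpha(K\cdot Y_k).$$
The outer multipliers commute with $\mathcal C$ and have norms at most $1$ and $C/E_i$. Minkowski's inequality with (7), (9), and (16) yields
$$\|F(x)\|_p\le Cp\,\Omega'(E_j/E_i)^{1/2}.$$

For each $k$, let $\mathcal U_k$ consist of these functions $F/(\delta_i\delta_jE_j)$ and the functions $Y_l/(\delta_lE_l)$ with $|l-k|\le8$. It has at most $C(k+1)$ members. Take $p=C\ln(1/\delta\lambda)\ge200$. By (1), $\vartheta=p\Omega'/\delta^2\Delta$ is as small as we wish. Every $f\in\mathcal U_k$ obeys
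$$\|f(x)\|_p\le C\sqrt\vartheta\,2^{-k/10}.$$

*Truncation.* Define
$$\Lambda_k(x)=\max_{f\in\mathcal U_k}\sup_{x'}\frac{|f(x')|^p}{(1+\Delta|x-x'|)^3}.$$
Each $f$ has energies at most $CE_k$. The one-dimensional Sobolev inequality in each variable, applied on each sublattice and combined with (9), extends the moment bound to the supremum of $|f|$ over a box of size $\max(2,t/E_k)\times E_k^{-1}$. A box of size $(t/\Delta)\times\Delta^{-1}$ is covered by $C4^k$ such boxes. Hence
$$\mathbb E\Lambda_k\le C(k+1)4^k\big(C\sqrt\vartheta\,2^{-k/10}\big)^p\le2^{-p-17k}.$$

Let $\kappa\ge0$ be the square of the kernel of $\psi(32e/\Delta)$, normalized to unit integral. Set
$$\chi_k=\kappa*(1+\Lambda_k)^{-1},\qquad\tilde Y=\sum_k\chi_kY_k .$$
Then $0\le\chi_k\le1$, the energies of $\chi_k$ are at most $\Delta/8$, and $\mathbb E(1-\chi_k)^4\le\mathbb E\Lambda_k$. By Hölder's inequality, $(1-\chi_k)Y_k$ has root mean square at most $C2^{-(p+17k)/4}2^{k/2}\Delta$. A time derivative costs a factor $CE_k$. Summing over $k$ gives the bound on $Z$.

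*Regularity.* Since $\Lambda_k(x')\ge\Lambda_k(x)(1+\Delta|x-x'|)^{-3}$, we have $\chi_k\le C/(1+\Lambda_k)$. For $f,f'\in\mathcal U_k$ it follows that
$$\chi_k|f|\le C,\qquad\chi_k(x)|f(x)f'(x')|\le C(1+\Delta|x-x'|).\tag{17}$$
Thus $|\chi_kY_k|\le C\delta_kE_k$. For $k\ge1$ this function has energies between $E_k/4$ and $4E_k$. Only $k\le j+5$ enters the first bound of (10), which follows. For $i\le j+10$ the second bound follows from the first.

For $i>j+10$, only the terms $\bar P_j\chi_k\hat Y_kr_i\chi_l\hat Y_l\bar P_j$ with $|k-i|,|l-i|\le4$ survive. Up to an error of norm $C\Delta/E_i^2$, the entries of $r_i$ are $0$ and $\pm(\sigma b_i^0+b_i^1)$. That error contributes $C\delta_i^2\Delta$.

Apply such a term to a function $v$, and put $v'=\chi_l\bar P_jv$, which has energies at most $5E_j$. Write
$$b_i^\alpha(Y_lv')(x)=(b_i^\alpha Y_l)(x)\,S^\alpha v'(x)+\int_yb_i^\alpha(y)Y_l(x-y)\big[v'(x-y)-S^\alpha v'(x)\big].$$
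The bracket compares points of the same sublattice. Its $L^1$ or $L^\infty$ norm is therefore at most $CE_j|y|$ times that of $v$. By (9) and (17), the integral contributes $C\delta_i^2E_j$ after multiplication by $\chi_kY_k$.

In the remaining term, the outer $\bar P_j$ allows $Y_k\cdot b_i^\alpha Y_l$ to be replaced by $F$. By (17), $\chi_k|F|\le C\delta_i\delta_jE_j$. This proves (10). ∎

### C. Free energy

**Lemma 4.** *With $V_*=\Delta^2V/t$, for each $\theta$,*
$$\ln(\Xi_\theta/\Xi)\le\tfrac12\gamma(1+C\gamma)V_*+o(V).$$

*Proof.* Substitute $\phi=Y+\Delta$ in $\Xi$. Jensen's inequality for $\mu$, with $\mathbb EY=0$, gives
$$\ln\frac{\Xi_\theta}\Xi\le\frac{\Delta^2V}{2U}+\mathbb E\Big[\Psi^0(Y)-\ln\frac{w(Y+\Delta)}{|w_\theta(\Delta)|}\Big].\tag{18}$$

Define $s_*$ by $I(s_*)=1/U-\gamma(1+\gamma)/t$. By (2), $\Delta^2\le s_*\le(1+C\gamma)\Delta^2$. Since $\delta\ll\gamma^2$, Eq. (15) gives $G(x,x)\le1/U'$ at $(\tilde Y,s_*)$. Then (4) bounds the supremum over $m$:
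$$\Psi^0(Y)\le\Phi_\theta(\tilde Y,s_*)+\ell_*(Z)+\frac{\|Z\|^2}{2U}-\tfrac12s_*I(s_*)V+C\delta V_*+o(V).$$

Convexity of $\ln w$ gives
$$\ln w(Y+\Delta)\ge2\ln w(\tilde Y+\Delta)-\ln w(\tilde Y+\Delta-Z).$$
Bound the last term by (3), and by (4) at $(\tilde Y+\Delta,0)$. This gives
$$\ln\frac{w(Y+\Delta)}{|w_\theta(\Delta)|}\ge\Phi_\theta(\tilde Y+\Delta,0)+\min_{\theta'}\ell_{\theta'}(Z)-\frac{C\|Z\|^2}U-\ln2 .$$

A gauge transformation turns the boundary condition $\theta'$ into $\theta$ and changes $D$ by an operator of norm $O(t/N+1/\beta)$. The operators $\mathcal D-i\eta$ defining $\ell_*$ and $\ell_{\theta'}$ then differ by at most $C\Delta$ in norm. The resolvent identity and (15) give
$$|\ell_*(Z)-\ell_{\theta'}(Z)|\le C\Delta U^{-1}\int|Z|.$$
By Lemma 3, all terms containing $Z$ contribute at most $C\delta V_*$ to (18).

It remains to compare $\mathbb E\Phi(\tilde Y+a,s)$ at $(a,s)=(0,s_*)$ and at $(\Delta,0)$. We pass through $(\Delta,s_*)$. The function is even in $a$, and
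$$\partial_a^2\Phi=-\tfrac12{\rm Re\,Tr}(\tau_1R)^2,\qquad\partial_s\Phi=\tfrac12{\rm Tr}\,G .$$
By (12), both derivatives differ from their values at $\tilde Y=0$ by at most $C\delta V/t$. At $\tilde Y=0$, $\Phi$ depends only on $a^2+s$. Hence
$$\mathbb E\big[\Phi(\tilde Y,s_*)-\Phi(\tilde Y+\Delta,0)\big]\le\frac V2\int_{\Delta^2}^{s_*}I(s)\,ds+C\delta V_*+o(V).$$
Using $I(\Delta^2)=1/U$, the main terms of (18) add up to
$$\frac V2\int_{\Delta^2}^{s_*}[-sI'(s)]\,ds\le\frac{Vs_*\gamma(1+\gamma)}{2t}.\qquad∎$$

## V. Results and discussion

### A. Block averages

Choose an even $L$ between $ht/\Delta$ and $2ht/\Delta$, and let $T=\Theta/\Delta$. Take $N$ and $\beta$ to be multiples of $4L$ and $4T$. A *cell* is an $L\times T$ rectangle of the corresponding grid. A *block* is a cell or the union of two adjacent cells.

For $\mathbf a=(a_1,a_2)\in(h\Delta\mathbb Z)^2$, let $\mathcal E_{\mathbf a}$ be the event that the two sublattice averages of $\phi$ in a block are within $h\Delta$ of $a_1$ and $a_2$. Put $a=(a_1+a_2)/2$ and $|\mathbf a|^2=(a_1^2+a_2^2)/2$.

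**Lemma 5.** *There is $c_1>0$, depending only on $\epsilon$, such that*
$$\ln{\rm Prob}(\mathcal E_{\mathbf a}^\#)\le-c_1(1+|\mathbf a|^2/\Delta^2)V_*+o(V),$$
*uniformly for $\big||a|-\Delta\big|\ge\epsilon\Delta$.*

*Proof.* Let $f=\Psi-\Phi_\theta(\cdot,0)\ge0$ and $\mathcal R_\theta=-\ln\mathbb E_\mu[1_{\mathcal E_{\mathbf a}^\#}e^{-f}]$. By (3), (5), and Lemma 4,
$$\ln{\rm Prob}(\mathcal E_{\mathbf a}^\#)\le-\min_\theta\mathcal R_\theta+\tfrac12\gamma(1+C\gamma)V_*+o(V).\tag{19}$$
For $\mu'\propto1_{\mathcal E_{\mathbf a}^\#}e^{-f}\mu$ we have $\mathcal R_\theta={\rm Ent}(\mu'|\mu)+\mathbb E_{\mu'}f$. By (8), a field with law $\mu'$ can be written $\phi=Y+X$ with
$$\mathcal R_\theta\ge\mathbb E\Big[\frac{\gamma\|X\|^2}{2t}+\frac{\|\dot X\|^2}{4\pi t\Omega^2}+f(\phi)\Big].\tag{20}$$
This split into noise and drift is in the spirit of Ref. [17].

Let $\Pi$ replace a field by its sublattice averages in each block. By (7) and (16), $\mathbb E\|\Pi Y\|^2\le Ct\Omega'V/L\le h^2\Delta^2V$.

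Suppose first that $|\mathbf a|\ge(1+\epsilon)\Delta$. Then $\mathbb E\|X\|^2\ge\mathbb E\|\Pi X\|^2\ge(|\mathbf a|-2h\Delta)^2V$. As $h,\gamma\ll\epsilon$, Eqs. (19) and (20) prove the claim.

Otherwise $|a|\le(1-\epsilon)\Delta$, and it suffices to show $\mathcal R_\theta>\gamma V_*$. Suppose not. Then
$$\mathbb E\|X\|^2\le2\Delta^2V,\qquad\mathbb E\|\dot X\|^2\le C\Omega^2\Delta^2V.$$
Write $\phi=\tilde Y+a+X'$ with $X'=X-a+Z$. The quantity $\mathcal N$ of Lemma 2 for $X'$ satisfies $\mathbb E\mathcal N^2\le C\Delta^2V$.

Let $\Pi'$ take sublattice averages over pairs of spatially adjacent blocks. Spatial reflection exchanges the sublattices, so $|\Pi'\phi-a|\le h\Delta$ on $\mathcal E_{\mathbf a}^\#$. Apply the Poincaré inequality in time to $X$, and in space, by duality, to the range of $P_{J+3}$. This gives
$$\|P_{J+3}(1-\Pi')X\|\le C(LE_J/t)\|X\|+CT\|\dot X\|.$$
Consequently
$$\big(\mathbb E\|P_{J+3}X'\|^2\big)^{1/2}\le C\big(2^Jh+\delta+\Theta\Omega/\Delta\big)\Delta\sqrt V.$$

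Use Lemma 2 with $\eta^2=s=(1-\epsilon/2)\Delta^2-a^2\ge\epsilon\Delta^2/2$. By (2), $I(a^2+s)\ge1/U+c\epsilon/t$. The order in which the parameters were chosen makes the mean error in Lemma 2 less than $c\epsilon V/2t$.

Taking $m=s$ in the definition of $\Psi$ and using concavity in $s$ gives
$$f\ge\frac s2\Big({\rm Tr}\,G-\frac VU\Big).$$
Thus $\mathbb Ef\ge c\epsilon^2V_*$. For $\gamma\ll\epsilon^2$ this contradicts $\mathcal R_\theta\le\gamma V_*$. ∎

### B. Long-range order

We now prove the theorem. Let $\phi_B$ be the average of $\phi$ over a block, and call the block *bad* if $\big||\phi_B|-\Delta\big|>2\epsilon\Delta$. A bad block realizes one of the events of Lemma 5. Since $|B|\Delta^2/t\ge h\Theta$, for large $N$ and $\beta$ the sum over these events
$$\sum_{\mathbf a}(1+|\mathbf a|^2/\Delta^2)\,{\rm Prob}(\mathcal E_{\mathbf a}^\#)^{|B|/V}$$
is bounded by a number $z$ that can be made arbitrarily small by taking $\Theta$ large. By (6), any $k$ blocks of one tiling are all bad with probability at most $z^k$. For small $z$, also
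$$\mathbb E(|\phi_B|-\Delta)^2\le5\epsilon^2\Delta^2.\tag{21}$$

Give each cell the sign of $\phi_B$. If two adjacent cells have opposite signs, then one of them or their union is bad. Each block accounts for at most four such edges, and the blocks belong to five tilings. A given domain wall of length $k$ therefore has probability at most $3^kz^{k/20}$.

Let $\beta/T\ge N/L$, and consider two cells in the same time row with opposite signs. Some simple closed wall crosses the segment between them an odd number of times. If it is contractible, it surrounds one of the cells. If not, its length $k$ is at least $N/L$. In either case it passes within distance $k$ of one of them. The signs thus differ with probability at most
$$C\sum_{k\ge4}k^29^kz^{k/20}\le\epsilon^2 .$$

Combined with (21), this shows that the average of $\phi$ over a whole row of cells has root mean square $\Delta[1+O(\epsilon)]$. Now let $\beta\to\infty$. This selects the half-filled ground state, which is unique by the Perron-Frobenius theorem.

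Two sum rules convert the result to $m_e$. Let $\bar\phi=N^{-1}\sum_n\phi_n$, and let $\bar\pi$ be the average of the conjugate momenta. Since $[\bar\phi,[H,\bar\phi]]=U\omega^2/N$, the spectral representation gives
$$\mathbb E|\bar\phi(\tau)-\bar\phi(0)|^2\le U\omega^2|\tau|/N.$$
The time average can therefore be dropped as $N\to\infty$.

Next let $O=i[\bar\pi,H]=\bar\phi/U+N^{-1}\sum_n(-1)^n\rho_n$. The Schwarz inequality for spectral moments gives
$$4\langle O^2\rangle^2\le\langle[\bar\pi,[H,\bar\pi]]\rangle\,\langle[O,[H,O]]\rangle,$$
and both double commutators are of order $1/N$. Hence $m_e=(\Delta/U)[1+O(\epsilon)]$ for large $N$. Rescaling $\epsilon$ completes the proof. ∎

### C. The phase boundary ($t\gg\omega$)

Let $\omega_c(\lambda)$ be the largest frequency below which the ground state is always ordered. The theorem gives
$$\frac{\omega_c}\Delta\ge\frac c{\sqrt\lambda\,\ln(1/\lambda)}\longrightarrow\infty\qquad(\lambda\to0).$$
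The phase boundary is therefore not asymptotic to $\omega=x\Delta$ for any constant $x$. In terms of $\mathcal L=\ln(t/\omega)\gg1$, the chain is ordered whenever
$$C\le\frac1\lambda\le\mathcal L+\tfrac12\ln\mathcal L-\ln\ln\mathcal L-C .$$
The two-cutoff criterion instead places the transition at $1/\lambda=\mathcal L+O(1)$.

The scale $\Omega$ has a simple interpretation, which is not part of the proof. Up to a constant it is the frequency of the amplitude mode [18]. The $2k_F$ phonon softens, so the interaction it mediates remains retarded well below the bare frequency. Two-cutoff scaling treats it as instantaneous there.

There is no conflict with existing numerical results. The DMRG values [3] are $g_c/\omega=2.21(3)$ and $2.79(5)$ at $t/\omega=5$ and $10$. They correspond to $\Delta/\omega\approx1.6$ and $1.4$, or to $\Delta/\Omega\approx2.9$ and $2.8$. With uncertainties of 10 to 15 per cent, these ratios do not distinguish the two criteria.

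### D. Fermions with spin

With spin, and with each species half filled, $w$ is replaced by $w^2$. Put $U=4g^2/\omega$ and keep $\lambda=U/2\pi t$. The action is then exactly $2(\mathcal S-\ln w)$, and we take $\mu\propto e^{-2(\mathcal S-\Psi)}$.

This halves $\mathcal C$ and doubles every free-energy term in Lemmas 4 and 5. The factor $N+1$ in (5) is squared, and the rest of the argument is unchanged. The theorem therefore holds for the order parameter per spin. In particular, $\omega_c/\Delta$ does not have the finite limit proposed in Ref. [7].

## VI. Conclusions

We have proved that the half-filled Holstein chain has charge-density-wave order, with an asymptotically mean-field order parameter, when $\lambda\to0$ and $\sqrt\lambda\ln(1/\lambda)\,\omega/\Delta\to0$. This includes phonon frequencies arbitrarily large compared with the gap.

Three questions remain open. (a) The bound on $\omega_c$ is one-sided. We expect a metal for $\Omega\gg\Delta$, but have not proved this or evaluated the constants. (b) The factor $\ln(1/\lambda)$ arises only from the truncation in Lemma 3 and is probably removable. (c) The method does not determine the nature of the transition.

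## References

1. J. E. Hirsch and E. Fradkin, Phys. Rev. B **27**, 4302 (1983).
2. R. H. McKenzie, C. J. Hamer, and D. W. Murray, Phys. Rev. B **53**, 9676 (1996).
3. R. J. Bursill, R. H. McKenzie, and C. J. Hamer, Phys. Rev. Lett. **80**, 5607 (1998).
4. L. G. Caron and C. Bourbonnais, Phys. Rev. B **29**, 4230 (1984).
5. C. Q. Wu, Q. F. Huang, and X. Sun, Phys. Rev. B **52**, 15683 (1995).
6. H. Bakrim and C. Bourbonnais, Phys. Rev. B **76**, 195115 (2007).
7. S. Zhao, Z. Han, I. Esterlis, and S. A. Kivelson, arXiv:2209.05498.
8. G. Benfatto, G. Gallavotti, and J. L. Lebowitz, Helv. Phys. Acta **68**, 312 (1995).
9. T. Kennedy and E. H. Lieb, Physica A **138**, 320 (1986); Phys. Rev. Lett. **59**, 1309 (1987).
10. J. L. Lebowitz and N. Macris, J. Stat. Phys. **76**, 91 (1994).
11. N. Macris and C.-A. Piguet, arXiv:cond-mat/9906008; T. Miyao, arXiv:1601.00765; T. Miyao, S. Okida, and H. Tominaga, arXiv:2104.03530.
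12. S. Fabbri and L. Goller, arXiv:2606.13075.
13. J. Fröhlich and E. H. Lieb, Commun. Math. Phys. **60**, 233 (1978); J. Fröhlich, R. Israel, E. H. Lieb, and B. Simon, *ibid.* **62**, 1 (1978).
14. D. Bakry and M. Émery, Lecture Notes in Math. **1123**, 177 (1985); S. Aida and D. Stroock, Math. Res. Lett. **1**, 75 (1994).
15. M. Talagrand, Geom. Funct. Anal. **6**, 587 (1996); F. Otto and C. Villani, J. Funct. Anal. **173**, 361 (2000).
16. T. Lyons, Rev. Mat. Iberoam. **14**, 215 (1998); M. Gubinelli, P. Imkeller, and N. Perkowski, Forum Math. Pi **3**, e6 (2015); P. Duch, arXiv:2109.11380.
17. N. Barashkov and M. Gubinelli, Duke Math. J. **169**, 3339 (2020).
18. P. A. Lee, T. M. Rice, and P. W. Anderson, Solid State Commun. **14**, 703 (1974).
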